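\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Rf}{\mathfrak{R}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\folio}{\mathsf{folio}}
\newcommand{\exc}{\mathsf{exc}}

\title{Deletion to minor-closed classes as fast as minor testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The \emph{folio} of a boundaried graph is the set of its rooted minors with at most $h$ vertices outside the boundary. The number of possible folios is doubly exponential. For this reason, the known algorithms that modify a graph so as to exclude a family $\Fc$ of minors on at most $h$ vertices pay at least one more exponential in $h$ than the algorithms that test for these minors. We remove this exponential. We prove that, in a graph of treewidth $w$ with $b$ boundary vertices, deletions and contractions on $k$ vertices produce only $2^{\poly(k,b,h,w)}$ different folios. Two algorithms follow, both taking $\Fc$ as part of the input. The first solves vertex deletion and edge deletion to $\Fc$-minor-free graphs in time $2^{2^{\poly(h)}\cdot\poly(k)}\cdot n^3$, which matches the best known dependence on $h$ for $k=0$. The second applies when $\Fc$ contains a planar graph, handles every modification of size $k$ that consists of deletions and contractions, and runs in time $2^{\poly(k,h)}\cdot n$. We also show that minimal representatives of folios have size single-exponential in $b$, $h$, and their treewidth.
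\end{abstract}

\section{Introduction}

Given a graph $G$, a finite family $\Fc$ of graphs, and an integer $k$, can $G$ be made $\Fc$-minor-free by $k$ local changes? This question contains \textsc{Vertex Cover}, \textsc{Feedback Vertex Set}, and \textsc{Planarization}, and for $k=0$ it is the minor testing problem of Robertson and Seymour~\cite{RS13}. It has two natural parameters: the budget $k$, and the largest number $h$ of vertices of a graph in $\Fc$.

Most of the effort has gone into the first one. For fixed $\Fc$, vertex deletion can be solved in time $2^{\poly_\Fc(k)}\cdot n^2$~\cite{SST2,MSST}, and in time $2^{O_\Fc(k)}\cdot n^{O(1)}$ if $\Fc$ contains a planar graph~\cite{FLMS,Kim}. Morelle, Sau, and Thilikos~\cite{MST} reached the former bound for a broad family of modifications, described by \emph{replacement actions}. They point out that the degree of their polynomial is at least doubly exponential in $h$. Gorsky, Seweryn, and Wiederrecht~\cite{GSW} made this degree absolute, and solve vertex deletion in time $2^{f(h)\cdot k^{16}}\cdot n^2$ for a computable function $f$.

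The dependence on $h$ is much better understood when $k=0$. Minor testing takes time $2^{\poly(h,w)}\cdot n$ on graphs of treewidth $w$~\cite{ADFST}. By the recent bound of Cavallaro, Gorsky, Kreutzer, Thilikos, and Wiederrecht~\cite{CGKTW} on the linkage function, it takes time $2^{2^{\poly(h)}}\cdot n^2$ on all graphs. These bounds do not carry over to modification, because of a quantifier alternation. To find a minor, a dynamic program stores one partial model per state. To find a modification that destroys \emph{all} models, it stores the \emph{set} of partial models that survive, that is, a folio. There are $2^{2^{\poly(h,w)}}$ folios. Baste, Sau, and Thilikos~\cite{BST} showed that $2^{O_h(w\log w)}$ states are enough, but their hidden constant comes from protrusion replacement, and thus from the same doubly exponential count. So, as far as we know, all existing methods are at least doubly exponential in $h$ when $\Fc$ contains a planar graph, and at least triply exponential in general.

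\subparagraph{Our results.}
We show that the alternation does not cost an exponential. In any given graph of treewidth $w$, only single-exponentially many folios can be reached by deleting and contracting on $k$ vertices (Theorem~\ref{th:few}). Hence every replacement action that produces minors, hereditary or not, can be handled in time $2^{\poly(k,h,w)}\cdot n$ (Theorem~\ref{th:tw}). If $\Fc$ contains a planar graph, this gives time $2^{\poly(k,h)}\cdot n$ on all graphs (Corollary~\ref{cor:planar}). Under the Exponential Time Hypothesis the exponent must be at least linear in $h$, already for $k=0$ and a path.

For arbitrary $\Fc$, we solve vertex deletion and edge deletion in time $2^{2^{\poly(h)}\cdot\poly(k)}\cdot n^3$ (Theorem~\ref{th:main}). Lowering the height of this tower would improve the best known algorithm for minor testing. We do not optimize the degrees of the polynomials, and for a fixed family $\Fc$ we claim no improvement over earlier work.

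The same proof bounds the size of representatives (Theorem~\ref{th:rep}). For instance, a minor-minimal graph containing two given planar graphs on $h$ vertices has $2^{\poly(h)}$ vertices, where the bound of Lagergren~\cite{Lag} is triply exponential.

\subparagraph{Our techniques.}
Suppose that deleting a set $S$ removes a graph from the folio. Then $S$ meets every linkage that realizes some fixed pairing. Our first step shows that, away from single-exponentially many marked vertices, this can only happen because $S$ decreases the value of a \emph{flow}. If many disjoint regions could each carry their share of the linkage around $S$, but with the paths permuted, then we can line up enough of them for the permutations to cancel. Rerouting along two consecutive crossings, and cancelling a permutation by repeating it, are ideas from the theory of vital linkages~\cite{RS21,KW}. What matters here is to line up the regions at single-exponential cost. An iterated Erd\H{o}s--Szekeres argument would cost the very exponential that we want to save.

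The second step studies sets $S$ that decrease a flow. The minimum separators of the flow can be arranged in a chain, along which the folios of the two sides are monotone, as in~\cite{Lag}. On a stretch of the chain where both are constant, we prove that a modification affects the folio only through a partial injection between the paths of the flow. Between two stretches we recurse, in the manner of the treewidth reduction of Marx, O'Sullivan, and Razgon~\cite{MOR}. The drop in the flow increases at each level, so the depth is at most $k$.

For general $\Fc$ we also need to reduce the treewidth to $2^{\poly(h)}\cdot\poly(k)$. The irrelevant vertex arguments of~\cite{SST1,MST} colour each flap of a flat wall by its whole folio, which requires doubly exponentially many colours. We colour flaps by individual members of their folios, as is done for minor testing in~\cite{RS13,CGKTW}, and reduce this case to the irrelevant vertex theorem of~\cite{BST}.

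\subparagraph{Organization.}
Section~\ref{sec:def} contains the definitions and the statements of the results, and Section~\ref{sec:flat} the tools on flat walls. The algorithms are given in Section~\ref{sec:algo}, assuming two ingredients. The irrelevant vertex lemma is proved in Section~\ref{sec:irr}. The bound on the number of folios is proved in Sections~\ref{sec:link} and~\ref{sec:count}, which do not use flat walls. Section~\ref{sec:conc} lists open problems.

\section{Definition of the problem and results}\label{sec:def}

\subsection{Basic definitions}

Graphs are finite and simple, and $n=|V(G)|$. The symbol $\poly$ stands for a polynomial with positive coefficients that depend on nothing. For $U\subseteq V(G)$, the set $N(U)$ consists of the vertices outside $U$ with a neighbour in $U$. A \emph{linkage} is a union of disjoint paths, and two linkages are \emph{equivalent} if they join the same pairs of vertices. We write $\kappa_U(A,A')$ for the maximum number of disjoint paths of $G[U]$ from $A\cap U$ to $A'\cap U$. A subset of $U$ that meets all such paths is a \emph{separator} of $(U,A,A')$. We use two standard facts on tree decompositions.

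\begin{proposition}[\cite{RS5,FLMS}]\label{prop:td}
Fix a tree decomposition of $G$ of width $w$.
\begin{enumerate}
\item[(a)] If a family of connected vertex sets has no $m$ pairwise disjoint members, then the union of fewer than $m$ bags meets all its members.
\item[(b)] Any $m$ bags can be extended to at most $2m$ bags, with union $X$, such that $|N(U)|\le 2w+2$ for every component $U$ of $G-X$.
\end{enumerate}
\end{proposition}

\subparagraph{Folios.}
A \emph{boundaried graph} is a pair $(G,B)$ with $B\subseteq V(G)$. A graph $J$ with $B\subseteq V(J)$ is a \emph{rooted minor} of $(G,B)$ if it has a minor model in $G$ in which the branch set of each $x\in B$ contains $x$. Fix $h\ge1$. The \emph{folio} $\folio(G,B)$ is the set of rooted minors with at most $h$ vertices outside $B$, up to isomorphisms fixing $B$. If $|B|\le b$, it has at most $\nu(b):=2^{(b+h)^2}$ members. We omit $B$ when it is clear. For $U\subseteq V(G)$, let $G\langle U\rangle$ be the graph on $U\cup N(U)$ formed by the edges with an end in $U$, with boundary $N(U)$.

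\begin{observation}\label{obs:glue}
Let $G$ be built from the disjoint union of at most three boundaried graphs $(G_i,B_i)$ by identifying boundary vertices, deleting boundary vertices, and adding edges between boundary vertices. Let $B$ be a set of the resulting boundary vertices. For a fixed sequence of such operations, $\folio(G,B)$ is an inclusion-monotone function of the sets $\folio(G_i,B_i)$, computable in time $2^{\poly(h,\sum_i|B_i|)}$.
\end{observation}

\begin{proof}
We claim that $J\in\folio(G,B)$ exactly when $J$ belongs to the folio of a graph built in the same way from some $J_i\in\folio(G_i,B_i)$. Such a graph is a rooted minor of $(G,B)$, which gives one direction. Conversely, take a model of $J$. A component of the preimage of a branch set in $G_i$ either avoids $B_i$, and then it is the whole branch set of a vertex outside $B$, or it can be partitioned into connected sets with one vertex of $B_i$ each. Contracting these sets, and keeping the unused boundary vertices, yields $J_i$. The claim can be tested by brute force.
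\end{proof}

\subparagraph{Frames.}
Let $J\in\folio(G,B)$. Fix a model of $J$, one edge of $G$ for each edge of $J$, and in each branch set a minimal nonempty tree containing the ends of the chosen edges and the boundary vertex that lie in this set. The union $M$ of these edges and trees is a \emph{frame} of $J$. Its \emph{keys} are the vertices of $B$, the ends of the chosen edges, and the vertices whose degree in $M$ is not two. The number of keys and the sum of their degrees are $O((|B|+h)^2)$, and every cycle of $M$ contains at least three keys. The frame consists of its keys and of internally disjoint paths between them. If we replace these paths by other internally disjoint paths with the same ends and no key inside, then the result still has $J$ as a rooted minor.

\subparagraph{Reductions.}
Let $S\subseteq V(G)\setminus B$. An \emph{$S$-reduction} of $(G,B)$ is a graph $G'=(G-Z-D)/C$, with boundary $B$, where
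\begin{itemize}
\item $Z\subseteq S$,
\item $D$ and $C$ are disjoint sets of edges of $G[S\cup B]-Z$, each edge having an end in $S$, and
\item no two vertices of $B$ are joined by a path with all its edges in $C$.
\end{itemize}
The graph $G'$ is a rooted minor of $G$ and contains $G-S$. Therefore
\begin{equation}\label{eq:sandwich}
\folio(G-S)\subseteq\folio(G')\subseteq\folio(G).
\end{equation}

\begin{observation}\label{obs:merge}
If we drop the third condition, and allow $Z$ to contain boundary vertices, then $(G-Z-D)/C$ arises from an $S$-reduction by deleting and identifying boundary vertices.
\end{observation}

\begin{proof}
First delete $Z\setminus B$ and $D$, and contract a maximal subset of $C$ that satisfies the third condition. Every other edge of $C$ now joins two boundary vertices.
\end{proof}

\subsection{Definition of the problem and main results}

Let $\Fc$ be a nonempty family of graphs with at most $h$ vertices each, and let $\exc(\Fc)$ be the class of graphs with no minor in $\Fc$. Following~\cite{MST}, a \emph{replacement action} $\Lc$ assigns to each graph $H_1$ a set of pairs $(H_2,\phi)$, where $\phi$ maps some of the vertices of $H_1$ onto $V(H_2)$. To apply such a pair to $H_1=G[S]$, delete the vertices of $S$ on which $\phi$ is undefined, identify each fibre of $\phi$ to one vertex, and replace the edges among the resulting vertices by those of $H_2$. The problem \textsc{$\Lc$-Replacement to $\exc(\Fc)$} asks whether this can be done for some $S$ with $|S|\le k$ so that the result lies in $\exc(\Fc)$. We assume that $\Lc$ is invariant under isomorphism and that membership in $\Lc(H_1)$ can be tested in time $2^{\poly(|V(H_1)|)}$.

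We call $\Lc$ a \emph{minor action} if the fibres of $\phi$ are always connected in $H_1$ and every edge of $H_2$ is the image of an edge of $H_1$. The modified graph is then an $S$-reduction of $(G,\emptyset)$. Examples are vertex deletion, edge deletion, edge contraction, their combinations, and their variants in which the modified set has to be independent, connected, or a matching.

\begin{theorem}\label{th:main}
Given $G$, $k$, and $\Fc$, one can decide in time $2^{2^{\poly(h)}\cdot\poly(k)}\cdot n^3$ whether deleting at most $k$ vertices from $G$ gives a graph in $\exc(\Fc)$. The same holds for deleting at most $k$ edges.
\end{theorem}

\begin{theorem}\label{th:tw}
Let $\Lc$ be a minor action. Given $k$, $\Fc$, and a graph $G$ of treewidth at most $w$, one can solve \textsc{$\Lc$-Replacement to $\exc(\Fc)$} in time $2^{\poly(k,h,w)}\cdot n$.
\end{theorem}

\begin{corollary}\label{cor:planar}
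If $\Lc$ is a minor action and $\Fc$ contains a planar graph, then \textsc{$\Lc$-Replacement to $\exc(\Fc)$} can be solved in time $2^{\poly(k,h)}\cdot n$.
\end{corollary}

These algorithms rest on the following combinatorial statement.

\begin{theorem}\label{th:few}
Let $(G,B)$ have treewidth at most $w$ and $|B|\le b$. The $S$-reductions of $(G,B)$, taken over all $S$ with $|S|\le k$, have at most $2^{\poly(k,b,h,w)}$ different folios.
\end{theorem}

A boundaried graph is \emph{minimal} if none of its proper rooted minors has the same folio.

\begin{theorem}\label{th:rep}
A minimal boundaried graph with $b$ boundary vertices and treewidth $w$ has at most $2^{\poly(b,h,w)}$ vertices, and at most $2^{2^{\poly(b,h)}}$ vertices whatever its treewidth. In particular, a minor-minimal graph containing two given graphs with at most $h$ vertices as minors has at most $2^{2^{\poly(h)}}$ vertices, and at most $2^{\poly(h)}$ if both are planar.
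\end{theorem}

\section{Flat walls}\label{sec:flat}

We use the framework of Sau, Stamoulis, and Thilikos~\cite{SST3}, whose definitions are reproduced in~\cite[Sections 3 and 5]{MST}. We recall the parts that our arguments touch.

\subparagraph{Flatness pairs.}
A \emph{flatness pair} $(W,\Rf)$ of a graph consists of a wall $W$ and a drawing in a disk of the part of the graph enclosed by the perimeter of $W$. This part, the \emph{compass}, is connected and is an edge-disjoint union of \emph{flaps}, one for each cell of the drawing. A flap $F$ meets the rest of the graph only in its \emph{base} $\partial F$, which has at most three vertices. The other vertices of $F$ form its \emph{interior}. A cycle $C$ of $W$ divides the flaps into the \emph{$C$-internal} ones, the \emph{$C$-external} ones, and those containing an edge of $C$. The flaps that are not $C$-external form the \emph{influence} of $C$. For a wall $W'\subseteq W$, these terms refer to its perimeter. A brick is \emph{internal} if it is disjoint from the perimeter, and $W^{(q)}$ is the central subwall of height $q$.

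As in~\cite{BST,SST3}, flatness pairs are \emph{tight} by convention. That is:
\begin{itemize}
\item[(T1)] an edge between two base vertices is a flap by itself;
\item[(T2)] any two vertices of $\partial F$ are joined by a path in $F$;
\item[(T3)] each component of the interior of $F$ is adjacent to every vertex of $\partial F$;
\item[(T4)] distinct nontrivial flaps have distinct bases;
\item[(T5)] the compass has $|\partial F|$ disjoint paths from $\partial F$ to the vertices on the boundary of the disk.
\end{itemize}
The pair is \emph{regular} if no flap is external or marginal to the perimeter, and no vertex of a base $\partial F$ is incident with two edges of $W$ in $F$. In that case, the edges of $W$ in a $W$-internal flap, if there are any, form a path between two base vertices or a subdivided claw whose leaves are the base. For a wall $W'\subseteq W$, a \emph{$W'$-tilt} of $(W,\Rf)$ is a flatness pair whose wall agrees with $W'$ off the perimeter, whose internal flaps are the $W'$-internal flaps of $\Rf$, and whose compass lies in the influence of $W'$. A $W'$-tilt can be computed in linear time, and it is regular if $(W,\Rf)$ is~\cite{SST3}.

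\begin{proposition}[{\cite{SST3}, see \cite[Proposition 3.3]{MST}}]\label{prop:flat}
Given a $K_h$-minor-free graph $G$ and an odd $r\geq 3$, one can find in time $2^{2^{\poly(h)}\cdot\poly(r)}\cdot n$ either a tree decomposition of $G$ of width $2^{\poly(h)}r$, or a set $A$ of $O(h^{24})$ vertices and a regular flatness pair of $G-A$ of height $r$ whose compass has treewidth at most $2^{\poly(h)}r$.
\end{proposition}

\begin{proposition}[\cite{CGKTW}]\label{prop:linkage}
If a linkage with $t$ paths spans $G$ and is equivalent to no other linkage of $G$, then $G$ has treewidth at most $2^{\poly(t)}$. A minimal boundaried graph $(G,B)$ has treewidth at most $2^{\poly(|B|,h)}$.
\end{proposition}

If $(W,\Rf)$ is a flatness pair of $G-A$, the \emph{augmented flap} $F^A$ is the graph $G[A\cup V(F)]$ with boundary $A\cup\partial F$, the base being numbered counterclockwise. The next statement is a special case of~\cite[Theorem 5.9]{BST}, in the form of~\cite[Proposition 5.2]{MST}. The height required there is polynomial in the linkage function evaluated at $O(a+h^2)$, and we have inserted the bound of Proposition~\ref{prop:linkage}.

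\begin{proposition}\label{prop:irr}
There is an odd $z(a,h)=2^{\poly(a,h)}$ with the following property. Let $|A|\le a$, and let $(W,\Rf)$ be a regular flatness pair of $G-A$ of height at least $z(a,h)$. Suppose that all internal bricks have the same set of augmented flaps in their influence, up to isomorphism. Then deleting the compass of a $W^{(9)}$-tilt from $G$ destroys no minor with at most $h$ vertices.
\end{proposition}

The following is the geometric part of~\cite[Lemma 5.2]{MST}, which goes back to~\cite{SST1}. That lemma also assumes homogeneity, but only in order to pass it on to the subwall.

\begin{proposition}\label{prop:conc}
Let $(W,\Rf)$ be a regular flatness pair of height at least $c_0(k+1)z$, where $c_0$ is an absolute constant and $z\ge9$ is odd, and let $T$ be a set of at most $2k$ vertices. Some subwall of height $z$ has a tilt $(W^*,\Rf^*)$ such that the central vertices of $W$, and all vertices of $T$ in the compass of $W^*$, lie in the influence of $W^{*(5)}$.
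\end{proposition}

\subparagraph{Rich walls.}
Suppose that every flap carries a subset of a set of $q$ colours. A wall $W'\subseteq W$ is \emph{$\mu$-rich} if, for every brick $C$ of $W'$, each colour carried by a flap in the influence of $W'$ is carried by at least $\mu$ flaps that are $C$-internal.

\begin{proposition}[\cite{GSW}]\label{prop:rich}
In a flatness pair of height $\poly(q,r,\mu)$ with coloured flaps, one can find a $\mu$-rich wall of height $r$ in time $\poly(q,r,\mu)\cdot|E(G)|$.
\end{proposition}

\begin{proof}
Theorem 1.1 of~\cite{GSW} concerns colours on vertices. Inside a flat wall of height $O(q^4s^6)$ it finds, in time $\poly(q,s)\cdot|E(G)|$, a wall of height $s$ that is flat by the same drawing, such that each colour in its compass appears inside each of its bricks. Give each vertex the colours of the flaps containing it, and apply this with $s=O(\mu r)$. Discard the three outer layers, so that every flap in the influence of what remains has a vertex in that compass. Then keep only every $O(\mu)$-th row and column. Each new brick $C$ encloses $\mu$ old bricks that are several rows or columns away from each other and from $C$. These give $\mu$ distinct $C$-internal flaps of each colour.
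\end{proof}

\section{The algorithms}\label{sec:algo}

\subsection{Main ingredients}

The first ingredient is Theorem~\ref{th:few}, proved in Section~\ref{sec:count}. The second one provides irrelevant vertices and is proved in Section~\ref{sec:irr}.

Let $(W,\Rf)$ be a flatness pair of $G-A$ with $|A|\le a$. Put $\ell=c_1(h^2+a)$, for a large absolute constant $c_1$. A \emph{sketch} of a flap $F$ is a rooted minor $J$ of $F^A$ such that
\begin{itemize}
\item $J$ and $F^A$ have the same edges inside the boundary,
\item $J$ has at most $\ell$ non-boundary vertices, and at least one if $F$ has a nonempty interior, and
\item each component of $J-(A\cup\partial F)$ is adjacent to every vertex of $\partial F$.
\end{itemize}
By (T3), every flap has a sketch. Up to isomorphism there are $q=2^{\poly(a,h)}$ possible sketches.

\begin{lemma}\label{lem:irr}
Let $(W,\Rf)$ be a regular flatness pair of $G-A$ with $|A|\le a$, and colour each flap by its sketches. Let $W'\subseteq W$ be a $(q+\ell)$-rich wall of height at least $c_0(k+1)z(a,h)$, and let $v$ be a central vertex of $W'$. For every set $S$ of at most $k$ vertices and edges, every minor of $G-S$ with at most $h$ vertices is a minor of $G-S-v$.
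\end{lemma}

\subsection{Bounded treewidth: proofs of Theorem~\ref{th:tw} and Corollary~\ref{cor:planar}}

Using~\cite{Kor}, compute a nice tree decomposition of width at most $2w+1$, with $O(wn)$ nodes and with empty bags at the root and the leaves. For a node $t$, let $B_t$ be its bag and $U_t$ the set of vertices forgotten at or below $t$. Let $G_t$ be the graph on $U_t\cup B_t$ formed by the edges with an end in $U_t$.

A \emph{partial solution} at $t$ is a tuple $(S,Z,D,C)$, where $Z\subseteq S\subseteq V(G_t)$, $|S|\le k$, and $D,C$ are disjoint sets of edges of $G_t[S]-Z$. Its \emph{record} consists of
\begin{itemize}
\item the graph $G_t[S]$ with $Z$, $D$, and $C$ marked, up to isomorphisms fixing $S\cap B_t$, and
\item the folio of $(G_t-Z-D)/C$, with the images of $B_t\setminus Z$ as boundary.
\end{itemize}
We compute bottom-up the set of records that occur at each node, removing duplicates.

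At an introduce node, we add an isolated vertex and choose whether it is in $S$ and in $Z$. At a node that forgets $v$, we add the edges from $v$ to the bag, choose for those with both ends in $S\setminus Z$ whether they go to $D$, to $C$, or to neither, and remove $v$ from the bag. At a join node, we combine two records that agree on $S\cap B_t$ and $Z\cap B_t$. Combinations with $|S|>k$ are discarded. Contracting a newly added edge identifies two boundary vertices. So in each case Observation~\ref{obs:glue} computes the new folio from the old ones in time $2^{\poly(h,w)}$.

At the root, we accept if some record has no member of $\Fc$ in its folio and its marked graph describes a pair allowed by $\Lc$. Every pair of a minor action is described by a marking: let $C$ consist of spanning trees of the fibres, and $D$ of the edges between fibres that are not adjacent in $H_2$. So the algorithm is correct.

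By Observations~\ref{obs:merge} and~\ref{obs:glue} and Theorem~\ref{th:few}, applied to $(G_t,B_t)$, only $2^{\poly(k,h,w)}$ records occur at each node. This proves Theorem~\ref{th:tw}. The same procedure finds a solution by backtracking, and can forbid given vertices from entering $S$. With $k=0$ and $B$ kept in all bags, it computes $\folio(G,B)$ in time $2^{\poly(|B|,h,w)}\cdot n$.

If $\Fc$ contains a planar graph, then the graphs in $\exc(\Fc)$ have treewidth at most $\poly(h)$~\cite{CC,RST}. A solution $S$ satisfies $G-S\in\exc(\Fc)$. So we may reject if~\cite{Kor} reports that the treewidth exceeds $k+\poly(h)$, and apply Theorem~\ref{th:tw} otherwise. This proves Corollary~\ref{cor:planar}. \qed

\subsection{The general case: proof of Theorem~\ref{th:main}}

For vertex deletion, we use iterative compression~\cite{RSV}. At the cost of a factor $2^{k+1}n$, we may assume that we are given a set $X$ with $|X|\le k+1$ and $G-X\in\exc(\Fc)$, and that the solution must avoid $X$. For edge deletion, we obtain such a set $X$ by solving vertex deletion first; if there is none, we reject. In both cases $G-X$ is $K_h$-minor-free, so $G$ has at most $\poly(k,h)\cdot n$ edges.

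Let $a=O(h^{24})$ exceed the size of the set in Proposition~\ref{prop:flat} by $h$. Let $r_2$ be the height required by Lemma~\ref{lem:irr}. Let $r_1\ge10(2k+h)$ be large enough for Proposition~\ref{prop:rich} to give a $(q+\ell)$-rich wall of height $r_2$ with $q$ colours. Let $r_0$ be large enough for it to give a $1$-rich wall of height $r_1$ with $k+1$ colours. All three heights can be taken odd and at most $2^{\poly(h)}\cdot\poly(k)$.

\subparagraph{Step 1 (finding a flat wall).}
Apply Proposition~\ref{prop:flat} to $G-X$ and $r_0$. If it returns a tree decomposition, then $G$ has treewidth at most $2^{\poly(h)}\cdot\poly(k)$, and we finish by Theorem~\ref{th:tw}. Otherwise we have a set $A_0$ and a regular flatness pair of $G-X-A_0$.

\subparagraph{Step 2 (bounding the number of apices).}
Give a flap the colour $x\in X$ if $x$ has a neighbour in it, and find a $1$-rich wall $W_1$ of height $r_1$. Let $X_1$ be the set of colours in its influence.

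If $|X_1|\ge h$, reject. To see that this is correct, take $2k+h$ bricks of $W_1$ that are far apart. Their influences are disjoint connected subgraphs of $G-X$, each adjacent to every vertex of $X_1$. A solution touches at most $2k$ of them and deletes no vertex of $X_1$. It therefore leaves a $K_{h,h}$-minor, and hence a $K_h$-minor.

Otherwise put $A=A_0\cup X_1$ and compute a $W_1$-tilt. Its compass has no neighbour in $X\setminus X_1$, so it is a regular flatness pair of $G-A$, and $|A|\le a$.

\subparagraph{Step 3 (irrelevant vertex).}
The augmented flaps of this pair have treewidth at most $2^{\poly(h)}\cdot\poly(k)$. Compute their folios, with $\ell$ in place of $h$, and read off their sketches. Find a $(q+\ell)$-rich wall of height $r_2$, delete one of its central vertices, and return to Step 1. By Lemma~\ref{lem:irr}, every solution for the smaller graph is a solution for $G$. Conversely, a solution for $G$ restricts to one for the smaller graph.

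\subparagraph{Running time.}
Each step takes time $2^{2^{\poly(h)}\cdot\poly(k)}\cdot n$ and is executed at most $n$ times. Iterative compression contributes the last factor $n$. \qed

\section{Irrelevant vertex}\label{sec:irr}

We prove Lemma~\ref{lem:irr}. Given a model, we replace each flap by one of its sketches, in such a way that the model survives and Proposition~\ref{prop:irr} becomes applicable.

\begin{proof}[Proof of Lemma~\ref{lem:irr}]
Let $H$ be a minor of $G-S$ with at most $h$ vertices. Let $T$ be the set of vertices that belong to $S$ or are ends of edges of $S$. Apply Proposition~\ref{prop:conc} to a $W'$-tilt and $T$, obtaining $(W^*,\Rf^*)$ of height $z(a,h)$. Let $S^*$ consist of the members of $S$ that have no vertex in the compass of $W^*$.

Call a flap of $\Rf^*$ \emph{inner} if it is in the influence of an internal brick of $W^*$, and \emph{central} if it is $W^{*(9)}$-internal. The vertex $v$ and the vertices of $T$ in the compass all lie in central flaps. Inner flaps are $W^*$-internal, since a flap containing edges of two disjoint cycles of the wall would need four base vertices. So they are flaps of $\Rf$. Let $\mathcal{J}$ be the set of sketches of inner flaps. Each internal brick $C$ of $W^*$ encloses a brick of $W'$. Hence every member of $\mathcal{J}$ is a sketch of at least $q+\ell$ flaps that are $C$-internal.

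\subparagraph{Choosing the sketches.}
Let $M$ be a frame of $H$ in $G-S$, and declare the vertices of $A\cap V(M)$ to be keys as well. The number of keys and the sum of their degrees are $O(h^2+a)$. The \emph{trace} of $M$ in an inner flap $F$ consists of the vertices of $M$ in the interior of $F$, the edges of $M$ incident with them, and the ends of these edges. Call $F$ \emph{special} if its trace contains a key. There are at most $\ell$ special flaps.

Let $F$ be special. Its trace consists of $O(h^2+a)$ keys and paths. In each component of the interior of $F$ that the trace meets, add paths that connect the parts of the trace and join them to every base vertex. This takes $O(h^2+a)$ paths in all. Now contract every edge between two interior vertices of which one has degree two and is not a key, and add the edges of $F^A$ inside the boundary. The result is a sketch of $F$ that contains the trace, with its paths shortened. Assign this sketch to $F$.

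Let $F$ be an inner flap that is not special. Its trace is a union of paths between base vertices. It contains no cycle, as it has no key, and two disjoint paths would need four base vertices. So the trace is empty or is one path between two base vertices. \emph{Every} sketch of $F$ contains a path between these two vertices through its interior, so we are free to choose. For each internal brick $C$ and each $J\in\mathcal{J}$, assign $J$ to a non-special $C$-internal flap having $J$ as a sketch. These flaps can be chosen distinct, since $q+\ell$ candidates are available for each of at most $q$ sketches. Assign arbitrary sketches to the remaining inner flaps.

Let $G^*$ be obtained from $G$ by replacing each inner augmented flap by the sketch assigned to it. By the choices above, $H$ is a minor of $G^*-S^*$.

\subparagraph{The wall survives.}
Keep the same cells. Inside an inner flap, replace the path or the claw of $W^*$ by a path or a claw with the same ends in the sketch. This is possible because some component of the interior of the sketch is adjacent to the whole base; flaps with empty interior have not changed. The wall uses the same base vertices of each cell as before. So the pair remains regular, and each cell has the same position with respect to each cycle of the wall. Conditions (T1)--(T4) hold by the definition of a sketch. For (T5), at most one path of a disjoint family runs through the interior of a given flap, and it can be rerouted through the sketch.

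We thus have a regular flatness pair of $G^*-A$ in which the set of augmented flaps in the influence of every internal brick is exactly $\mathcal{J}$. The set $S^*$ avoids the compass. Deleting it changes all augmented flaps in the same way, by removing some vertices of $A$ and some edges inside $A$. So Proposition~\ref{prop:irr} applies to $G^*-S^*$.

The compass of a $W^{*(9)}$-tilt contains all central flaps. Hence $H$ is still a minor of $G^*-S^*$ after we delete all vertices of the central flaps. That graph is a minor of the graph obtained from $G-S^*$ by deleting all vertices of the original central flaps, which is a subgraph of $G-S-v$.
\end{proof}

\section{From linkages to flows}\label{sec:link}

Fix an integer $\beta\ge1$. Let $U\subseteq V(G)$. A set $S\subseteq U$ is \emph{visible} in $U$ if there are $P,P'\subseteq N(U)$ with
\[
\kappa_{U\setminus S}(N(P),N(P'))<\min\{\beta,\ \kappa_U(N(P),N(P'))\},
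\]
and \emph{invisible} otherwise. We show that, in all but a few regions of the graph, a set that changes the folio is visible.

\begin{lemma}\label{lem:flow}
Let $S$ be invisible in $U$, let $s\le\beta$, and let $x_1,\dots,x_s,y_1,\dots,y_s\in N(U)$, with repetitions allowed. Suppose that $G[U]$ has $s$ disjoint paths, the $j$-th going from a neighbour of $x_j$ to a neighbour of $y_j$. Then, for some permutation $\sigma$, the graph $G[U\setminus S]$ has $s$ disjoint paths, the $j$-th going from a neighbour of $x_j$ to a neighbour of $y_{\sigma(j)}$.
\end{lemma}

\begin{proof}
Attach to $G[U\setminus S]$ a separate copy of each $x_j$ and each $y_j$. If the paths do not exist, then by Menger's theorem fewer than $s$ vertices separate the copies of the $x_j$ from those of the $y_j$. Let $Y$ be the part of this separator in $U$, and let $I$ and $I'$ index the copies of the $x_j$ and of the $y_j$ outside it. Then $|Y|<|I|+|I'|-s\le|I\cap I'|$. For $P=\{x_j: j\in I\}$ and $P'=\{y_j:j\in I'\}$, we get $\kappa_{U\setminus S}(N(P),N(P'))\le|Y|$, while $\kappa_U(N(P),N(P'))\ge|I\cap I'|$. So $S$ is visible.
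\end{proof}

\begin{lemma}\label{lem:reroute}
There is $m=2^{\poly(t,\beta)}$ with the following property. Let $L$ be a linkage in $G$ with at most $t$ paths. Let $U_1,\dots,U_m$ be disjoint connected sets that contain no end of $L$, with $|N(U_i)|\le\beta$, and let $S_i$ be invisible in $U_i$. Then, for some $i$, some linkage equivalent to $L$ avoids $S_i$.
\end{lemma}

\begin{proof}
Put $m_3=2(\beta!)^2$, $m_2=8^\beta m_3$, $m_1=2^{(t+\beta)^2}m_2$, $\rho=3\beta m_1$, and $m=(2\rho)^\beta$. Suppose that every linkage equivalent to $L$ meets every $S_i$.

The \emph{lanes} of $i$ are the components of the subgraph of $L$ induced by $U_i$. Each $i$ has at least one lane. It has at most $\beta$, because different lanes are preceded on $L$ by different vertices of $N(U_i)$. Choose $L$ in its equivalence class so that the total number of lanes, over all $i\in[m]$, is minimum. We shrink a set $I$ of indices, initially $[m]$, in three stages, and then reroute.

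\subparagraph{Stage 1 (disjoint hulls).}
We cut the paths of $L$ into \emph{segments}. A segment is cut at a vertex, which becomes an end of both parts, and no such vertex will lie in a set $U_i$ with $i\in I$. Initially the segments are the paths of $L$. If $i\in I$ has a lane on a segment $\Sigma$, the \emph{hull} of $i$ on $\Sigma$ is the shortest subpath of $\Sigma$ containing all these lanes.

Suppose that a vertex $u$ lies in hulls of at least $|I|/\rho$ indices of $I$. Keep only these indices, except the one with $u\in U_i$ if it exists, and cut at $u$. Each remaining index now has lanes on one more segment than before. So this happens at most $\beta-1$ times. Each time $|I|$ is divided by at most $2\rho$, and $|I|\ge2\rho$ holds throughout.

When no such vertex is left, say that two indices conflict if two of their hulls intersect. Direct each segment arbitrarily. Two hulls intersect only if one contains the first vertex of the other, so there are fewer than $\beta|I|^2/\rho$ conflicting pairs. By Tur\'an's theorem, there is a conflict-free subset of size at least $|I|/(1+2\beta|I|/\rho)\ge\rho/(3\beta)=m_1$. Replace $I$ by it. There are at most $t+\beta$ segments.

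\subparagraph{Stage 2 (a common adjacency).}
A \emph{bridge} of $i$ is a path of $G[U_i]$ whose ends lie on different segments and which has no other vertex in $L$. Let $\Gamma_i$ be the graph on the segments that meet $U_i$, in which two segments are adjacent if a bridge of $i$ joins them. As $U_i$ is connected, so is $\Gamma_i$, and it has at most $\beta$ vertices. Keep $m_2$ indices that have the same graph $\Gamma_i=\Gamma$. Since the hulls are disjoint, each segment of $\Gamma$, once directed, orders $I$ linearly.

\subparagraph{Stage 3 (a common order).}
Let $\Sigma\Sigma'$ be an edge of $\Gamma$, and direct both segments arbitrarily. We claim that no four indices appear in the order $a,b,c,d$ on $\Sigma$ and in the order $b,a,d,c$ on $\Sigma'$.

Otherwise, take for each of the four a bridge between $\Sigma$ and $\Sigma'$. Reroute $\Sigma$ through the bridge of $a$, forward along $\Sigma'$, and back through the bridge of $d$. Reroute $\Sigma'$ through the bridge of $b$, forward along $\Sigma$, and back through the bridge of $c$. The two new paths are internally disjoint and keep their ends, so we obtain an equivalent linkage. In each of the four sets two lanes have been shortened and merged, and every other lane is kept whole or disappears. This contradicts the choice of $L$.

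Drop one index if $|I|$ is odd, and divide $I$ into a first and a second half according to each of the two orders. Equally many indices lie in both first halves and in both second halves. After possibly reversing $\Sigma'$, this number is at least one eighth of the original size of $I$. By the claim, the two orders cannot disagree within both of these sets. Keep one on which they agree.

Do this for each edge of a spanning tree of $\Gamma$. At least $m_3$ indices remain, and the segments of $\Gamma$ can be directed so that they all order $I$ in the same way.

\subparagraph{Rerouting.}
Keep every second index, so that any two remaining hulls on a segment have a vertex between them. Fix $i\in I$. On each segment of $\Gamma$, call the vertex just before the hull of $i$ its \emph{entry}, and the vertex just after it its \emph{exit}. For this purpose an end shared by two segments counts as two vertices.

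Apply Lemma~\ref{lem:flow} to the directed lanes of $i$, with $x_j$ and $y_j$ the vertices just before and just after the $j$-th lane. Replace the lanes by the resulting paths, which avoid $S_i$. Consider these paths together with the parts of the hulls of $i$ outside $U_i$. Every entry has one outgoing edge, every exit has one incoming edge, and every other vertex has one of each. After discarding cycles, we are left with disjoint paths from the entries to the exits. They define a permutation $\pi_i$ of $V(\Gamma)$.

As $|I|\ge(\beta!)^2$, some $\beta!$ indices have the same permutation $\pi$. Perform the replacement for all of them. The replacements do not interfere, because the hulls of one index avoid the hulls and the sets $U_j$ of the others. All segments meet these indices in the same order. So the path that starts at the beginning of $\Sigma$ finishes at the end of $\pi^{\beta!}(\Sigma)=\Sigma$. We obtain a linkage equivalent to $L$ that avoids $S_i$ for each of these indices, a contradiction.
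\end{proof}

From now on, $\beta=2w+2$.

\begin{lemma}\label{lem:mark}
Let $(G,B)$ have treewidth at most $w$ and $|B|\le b$. There are a set $X\supseteq B$ and a family $\Uc$ of components of $G-X$, both of size at most $2^{\poly(b,h,w)}$, such that $|N(U)|\le\beta$ for all $U\in\Uc$ and the following holds. If $S\subseteq V(G)\setminus X$ and $\folio(G-S)\ne\folio(G)$, then $S$ meets some $U\in\Uc$, and if $S\subseteq U$, then $S$ is visible in $U$.
\end{lemma}

\begin{proof}
For each $J\in\folio(G)$, fix a frame $M_J$ with key set $K_J$. Then $L_J=M_J-K_J$ is a linkage with $O((b+h)^2)$ paths. Let $T_J$ consist of $K_J$ and the ends of $L_J$. Say that a set $S\subseteq V(G)\setminus T_J$ \emph{blocks} $J$ if it meets every linkage of $G-K_J$ that is equivalent to $L_J$. If $S\subseteq V(G)\setminus T_J$ and $J\notin\folio(G-S)$, then $S$ blocks $J$.

Call a connected set $U\subseteq V(G)\setminus T_J$ with $|N(U)|\le\beta$ \emph{bad} for $J$ if some set that is invisible in $U$ blocks $J$. Invisibility in $G$ implies invisibility in $G-K_J$. So, by Lemma~\ref{lem:reroute}, there are at most $2^{\poly(b,h,w)}$ disjoint bad sets for $J$. By Proposition~\ref{prop:td}(a), that many bags of a fixed tree decomposition of width $w$ meet all of them. Take these bags, and one bag for each vertex of $T_J$, for each of the at most $\nu(b)$ graphs $J$. Let $X$ be the set given by Proposition~\ref{prop:td}(b).

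Let $\Uc$ consist of the components of $G-X$ that meet some $L_J$. The ends of $L_J$ are in $X$, so $L_J$ meets at most $|X|$ components. A set $S$ as in the statement blocks some $J$. Thus it meets $L_J$, and hence some $U\in\Uc$. Since $U$ avoids $X$, it is not bad for $J$. So $S$ is visible in $U$ if $S\subseteq U$.
\end{proof}

\section{Counting folios}\label{sec:count}

Fix $h$ and $w$. Let $f(k,b)$ be the maximum, over all $(G,B)$ of treewidth at most $w$ with $|B|\le b$, of the number of folios of $S$-reductions with $|S|\le k$. Clearly $f(0,b)=1$. We shall show that every relevant set $S$ is either divided by one of a few small cuts, which allows induction on $k$, or confined to a region where it can have only a few different effects.

\subsection{Cuts}

A \emph{cut} of $(G,B)$ of \emph{order} $|Y|$ is a partition $(U_1,Y,U_2)$ of $V(G)\setminus B$, with empty parts allowed, such that no edge joins $U_1$ to $U_2$. It \emph{splits} $S$ if $S\not\subseteq U_1$ and $S\not\subseteq U_2$. We use two kinds of cuts. The cut \emph{at} a vertex $x$ has $U_1=\emptyset$ and $Y=\{x\}$, and splits every set containing $x$. The cut \emph{around} a set $U$ has $U_1=U$ and $Y=N(U)\setminus B$, and splits every set that meets $U$ without being contained in it.

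\begin{lemma}\label{lem:split}
Fix a cut of order at most $p$. The $S$-reductions for which $|S|\le k$ and $S$ is split by this cut have at most
\[
2^{O((b+p)^2)}(k+1)^2\cdot\max\{f(k_1,b+p)f(k_2,b+p):\ k_1,k_2<k,\ k_1+k_2\le k\}
\]
different folios.
\end{lemma}

\begin{proof}
Let $B'=B\cup Y$, and let $G_i$ be the graph on $U_i\cup B'$ formed by the edges with an end in $U_i$. The numbers $k_i=|S\cap U_i|$ satisfy the stated inequalities. By Observation~\ref{obs:merge}, an $S$-reduction of $G$ is built from an $(S\cap U_1)$-reduction of $(G_1,B')$ and an $(S\cap U_2)$-reduction of $(G_2,B')$ as follows: glue them along $B'$, add some edges inside $B'$, and delete and identify some vertices of $B'$. There are $2^{O(|B'|^2)}$ choices for these operations. Now apply Observation~\ref{obs:glue}.
\end{proof}

\subsection{Chains of minimum separators}

A \emph{task} is a triple $(U,A,A')$ with $A,A'\subseteq U\subseteq V(G)\setminus B$. Fix a task with $\lambda:=\kappa_U(A,A')\ge1$, and put $Q=G\langle U\rangle$.

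Consider the separations $(V,V')$ of $G[U]$ of order $\lambda$ with $A\subseteq V$ and $A'\subseteq V'$. By submodularity, they form a lattice. Take a maximal chain $(V_1,V_1'),\dots,(V_r,V_r')$ in it, with the $V_i$ increasing and the $V'_i$ decreasing, and put $Y_i=V_i\cap V_i'$.

Every vertex $u$ of a minimum separator lies in some $Y_i$. Indeed, let $u\in V\cap V'$ for a member $(V,V')$ of the lattice. Then $u\in V_1'\cap V_r$. If $u$ is in no $Y_i$, then $u\in V_i'\setminus V_i$ and $u\in V_{i+1}\setminus V'_{i+1}$ for some $i$. The separation $(V_i\cup(V\cap V_{i+1}),\,V_i'\cap(V'\cup V'_{i+1}))$ has $u$ on both sides, so it lies strictly between these two members of the chain, a contradiction.

Fix disjoint paths $P_1,\dots,P_\lambda$ from $A$ to $A'$ in $G[U]$. The set $Y_i$ has exactly one vertex $y_i^a$ on $P_a$, which we give the \emph{label} $a$. Define
\[
Q_i^-=Q[V_i\cup N(U)]\qquad\text{and}\qquad Q_i^+=Q[V_i'\cup N(U)],
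\]
both with boundary $N(U)\cup Y_i$. We compare their folios for different $i$ by means of the labels. For $i\le j$, contracting subpaths of the $P_a$ shows that $Q_i^-$ is a rooted minor of $Q_j^-$ and that $Q_j^+$ is a rooted minor of $Q_i^+$. So both sequences of folios are monotone. A \emph{stretch} is a maximal interval of indices on which both are constant. There are at most $2\nu$ stretches, where $\nu=\nu(|N(U)|+\lambda)$.

Let $i_1<\dots<i_s$ be the ends of the stretches, so $s\le4\nu$. The vertices of $Y_{i_1}\cup\dots\cup Y_{i_s}$ are the \emph{markers} of the task. The other vertices of $U$ are partitioned into the following \emph{cells}:
\[
V_{i_1}\setminus Y_{i_1},\qquad V'_{i_s}\setminus Y_{i_s},\qquad (V'_{i_l}\cap V_{i_{l+1}})\setminus(Y_{i_l}\cup Y_{i_{l+1}})\quad(1\le l<s).
\]
Each cell has at most $2\lambda$ neighbours in $U$. A cell is \emph{long} if it lies between the two ends of one stretch, and \emph{short} otherwise. A short cell meets no $Y_i$, and therefore no minimum separator.

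\begin{lemma}\label{lem:long}
If $R$ is a long cell, then the $S$-reductions of $Q$ with $S\subseteq R$ have at most $(\lambda+1)^\lambda$ different folios.
\end{lemma}

\begin{proof}
Let $i<j$ be the ends of the stretch. Put $B_0=N(U)\cup(Y_i\cap Y_j)$, $Y^-=Y_i\setminus B_0$, and $Y^+=Y_j\setminus B_0$. From now on we use only the labels $a$ with $y_i^a\ne y_j^a$. Note that $Q_i^-$ avoids $Y^+$ and $Q_j^+$ avoids $Y^-$. Let $Q^0=Q[Y^-\cup R\cup Y^+]$. It contains the subpath of $P_a$ from $y_i^a$ to $y_j^a$, which we call the \emph{rail} of $a$.

For a sequence $\bar a=(a_1,\dots,a_e)$ of distinct labels, let $\Phi(\bar a)$ be the folio of $Q_i^-$ with boundary $B_0\cup\{y_i^{a_1},\dots,y_i^{a_e}\}$, where $y_i^{a_l}$ is renamed $l$. Define $\Phi^\circ(\bar a)$ in the same way after deleting the other vertices of $Y^-$. Since $Q_i^-$ and $Q_j^-$ have the same folio, Observation~\ref{obs:glue} shows that using $Q_j^-$ and $Y^+$ gives the same two sets. Define $\Psi(\bar a)$ like $\Phi(\bar a)$, from $Q_j^+$ or equivalently from $Q_i^+$. Write $\bar a\to\bar b$ if $Q^0$ has disjoint paths from $y_i^{a_l}$ to $y_j^{b_l}$ for $l=1,\dots,e$.

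\medskip\noindent\emph{Claim. If $\bar a\to\bar b$, then $\Phi(\bar a)=\Phi(\bar b)$ and $\Psi(\bar a)=\Psi(\bar b)$.}

\smallskip
Extend a model in $Q_i^-$ along the rails of $\bar a$. We obtain a model in $Q_j^-$ that avoids the other vertices of $Y^+$, so $\Phi(\bar a)\subseteq\Phi^\circ(\bar a)$. Next, a model in $Q_i^-$ that avoids the other vertices of $Y^-$ can be extended along the paths witnessing $\bar a\to\bar b$. Hence $\Phi(\bar a)\subseteq\Phi^\circ(\bar a)\subseteq\Phi(\bar b)$.

It remains to compare cardinalities. The number $|\Phi(\bar a)|$ depends only on the set $I$ of labels in $\bar a$; call it $\varphi(I)$. Say that two labels are \emph{adjacent} if a path of $Q^0$ joins their rails and avoids all other rails. Let $a\in I$ and $b\notin I$ be adjacent. We may switch from the rail of $a$ to that of $b$ while following the other rails of $I$. By the inclusion just proved, $\varphi(I)\le\varphi((I\setminus\{a\})\cup\{b\})$. Exchanging the roles of $a$ and $b$ gives equality. The labels whose rails lie in one component of $Q^0$ are connected under adjacency. So any two sets of labels that have equally many members in each component are related by a sequence of such moves. If $\bar a\to\bar b$, then $\bar a$ and $\bar b$ have this property. Thus $|\Phi(\bar a)|=|\Phi(\bar b)|$, and the inclusion is an equality. The argument for $\Psi$ is symmetric. This proves the claim.

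\medskip
Now let $Q'$ be an $S$-reduction of $Q$ with $S\subseteq R$. It contains $Q_i^-$ and $Q_j^+$ as subgraphs. Let $Q''$ be the subgraph of $Q'$ induced by $Y^-\cup Y^+$ and the non-boundary vertices that come from $R$. Take a maximum family $\Lambda$ of disjoint paths of $Q''$ from $Y^-$ to $Y^+$, each meeting these two sets only in its ends. Say that $\Lambda$ joins $\bar a$ to $\bar b$. As $Q''$ is a rooted minor of $(Q^0,Y^-\cup Y^+)$, we have $\bar a\to\bar b$.

By Menger's theorem, $Q''$ has a separation $(Z^-,Z^+)$ with $Y^-\subseteq Z^-$ and $Y^+\subseteq Z^+$, such that $Y=Z^-\cap Z^+$ consists of one vertex from each path of $\Lambda$. So $Q'$ is obtained by gluing
\[
Q^-=Q'[V(Q_i^-)\cup Z^-]\qquad\text{and}\qquad Q^+=Q'[Z^+\cup V(Q_j^+)]
\]
along $B_0\cup Y$. Performing the reduction in $Q_j^-$, and contracting the parts of $\Lambda$ from $Y$ to $Y^+$, shows that $\folio(Q^-,B_0\cup Y)\subseteq\Phi(\bar b)$. By the claim, this set equals $\Phi(\bar a)$. In the same way, $\folio(Q^+,B_0\cup Y)\subseteq\Psi(\bar a)=\Psi(\bar b)$.

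Let $Q^*$ be obtained from $Q_i^-$ and $Q_j^+$ by gluing along $B_0$ and identifying $y_i^{a_l}$ with $y_j^{b_l}$ for each $l$. Observation~\ref{obs:glue} gives $\folio(Q')\subseteq\folio(Q^*)$, with respect to the boundary $N(U)$. Contracting the paths of $\Lambda$ shows that $Q^*$ is a rooted minor of $Q'$, so the two folios are equal. Finally, $Q^*$ is determined by the partial injection $a_l\mapsto b_l$ on $[\lambda]$.
\end{proof}

The \emph{drop} of a set $S\subseteq U$ in the task is $\kappa_U(A,A')-\kappa_{U\setminus S}(A,A')$. It is at most $|S|$.

\begin{lemma}\label{lem:short}
For each short cell $R$ there is a list of at most $9^\lambda$ tasks $(R,A_1,A_1')$ with the following property. If $S\subseteq R$ has drop $\delta\ge1$ in $(U,A,A')$, then in some task of the list it has drop at least $\delta+1$ and satisfies $\kappa_{R\setminus S}(A_1,A_1')\le\kappa_{U\setminus S}(A,A')$.
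\end{lemma}

\begin{proof}
For each pair of disjoint sets $P,P'\subseteq N(R)\cap U$, put in the list the task with
\[
A_1=(A\cup N(P))\cap R\qquad\text{and}\qquad A_1'=(A'\cup N(P'))\cap R .
\]
Given $S$, let $Y$ be a separator of $(U\setminus S,A,A')$ of size $\lambda-\delta$. Let $O$ be the set of vertices reachable from $A$ in $G[U\setminus(S\cup Y)]$, so that $O\cap A'=\emptyset$. Choose $P=N(R)\cap O$ and $P'=(N(R)\cap U)\setminus(O\cup Y)$.

A path of $G[R\setminus(S\cup Y)]$ that starts in $A_1$ lies in $O$, so it does not end in $A_1'$. Hence $\kappa_{R\setminus S}(A_1,A_1')\le|Y\cap R|$, which gives the second assertion.

Let $Z$ be a minimum separator of $(R,A_1,A_1')$. We claim that $(Y\setminus R)\cup Z$ is a separator of $(U,A,A')$. Suppose that a path of $G[U]$ from $A$ to $A'$ avoids it. We show, by induction along the path, that its vertices outside $R$ lie in $O$. This is clear for a first vertex outside $R$, and for a step between two vertices outside $R$. A maximal subpath inside $R$ starts in $A_1$ and avoids $Z$, so it does not end in $A_1'$. It is therefore followed by a vertex of $N(R)\cap U$ outside $P'\cup Y$, and this vertex is in $O$. In particular the path ends outside $R$, in $O\cap A'$, which is impossible.

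Since $|Y|<\lambda$, the claim implies that $Z\neq\emptyset$. As $R$ meets no minimum separator, we get $|Y\setminus R|+|Z|\ge\lambda+1$. That is, $|Z|\ge|Y\cap R|+\delta+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:few}}

Let $k\ge1$, and take $X$ and $\Uc$ from Lemma~\ref{lem:mark}. We define tasks on levels $1,\dots,k$. Level $1$ consists of the tasks $(U,N(P)\cap U,N(P')\cap U)$ with $U\in\Uc$ and $P,P'\subseteq N(U)$. Level $d+1$ consists of the tasks that Lemma~\ref{lem:short} lists for the short cells of the tasks on level $d$. On every level we keep only the tasks with $1\le\lambda<\beta+k$.

A cell of a task on level $d$ has at most $\beta+2d(\beta+k)$ neighbours in $G$. This is at most $p:=\beta+2k(\beta+k)$, which does not depend on $b$. Each task has at most $4\nu(p)+1$ cells and at most $4\nu(p)(\beta+k)$ markers. So the total number of tasks, cells, and markers is at most $2^{\poly(k,b,h,w)}$. Let $\mathcal{C}$ consist of the cuts at the vertices of $X\setminus B$ and at all markers, and of the cuts around the members of $\Uc$ and around all cells. These cuts have order at most $p$.

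Consider a set $S\subseteq V(G)\setminus B$ with $|S|\le k$ that is split by no cut of $\mathcal{C}$. If $\folio(G-S)=\folio(G)$, then by~\eqref{eq:sandwich} all $S$-reductions have this folio. Otherwise we claim that $S$ lies in a long cell of some task.

Say that $S$ \emph{fits} a task $(U,A,A')$ on level $d$ if $S\subseteq U$, $\kappa_{U\setminus S}(A,A')<\beta$, and the drop of $S$ is at least $d$. These conditions force $d\le k$ and $1\le\lambda<\beta+k$, so the restrictions on the levels and on $\lambda$ discard no task that $S$ would fit. Since $S$ is not split, it avoids $X$. By Lemma~\ref{lem:mark}, it lies in a member of $\Uc$ and is visible there, so it fits a task on level $1$. Take a task of maximum level that $S$ fits. Since $S$ is not split, it avoids the markers and lies in one cell. If this cell were short, then by Lemma~\ref{lem:short} the set $S$ would fit a task on the next level. This proves the claim.

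If $S\subseteq U$, then an $S$-reduction of $(G,B)$ is obtained by replacing $G\langle U\rangle$ by one of its $S$-reductions. By Lemma~\ref{lem:long} and Observation~\ref{obs:glue}, each long cell therefore accounts for at most $(\beta+k)^{\beta+k}$ folios. Lemma~\ref{lem:split} accounts for the sets that are split. Altogether,
\[
f(k,b)\le 2^{\poly(k,b,h,w)}\cdot\max\{f(k_1,b+p)f(k_2,b+p):\ k_1,k_2<k,\ k_1+k_2\le k\}.
\]
The same inequality holds with the same $p$ for all smaller positive values of $k$. Let $\Theta$ be the value of the first factor at $k$ and $b+kp$. By induction on $k'$, we get $f(k',b')\le\Theta^{2k'-1}$ whenever $1\le k'\le k$ and $b'\le b+(k-k')p$. Hence $f(k,b)\le\Theta^{2k-1}=2^{\poly(k,b,h,w)}$. \qed

\subsection{Proof of Theorem~\ref{th:rep}}

Let $(G,B)$ be minimal, and take $X$ and $\Uc$ from Lemma~\ref{lem:mark}. Deleting any vertex $v\notin X$ changes the folio. So $\{v\}$ is visible in some $U\in\Uc$. This means that $v$ lies in a minimum separator of one of the at most $4^\beta$ tasks $(U,N(P)\cap U,N(P')\cap U)$, and that this task has $\lambda\le\beta$. Hence $v$ lies in one of the sets $Y_i$ of that task.

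Suppose that $Y_i\ne Y_j$ for two indices $i<j$ in one stretch. Gluing $Q_i^-$ to $Q_j^+$ along $N(U)$ and the labels gives a proper rooted minor of $Q$. It has the same folio as $Q$, because $Q_i^-$ and $Q_j^-$ have the same folio. This contradicts minimality. So each stretch contributes a single set $Y_i$, and
\[
|V(G)|\le|X|+|\Uc|\cdot4^\beta\cdot2\nu(2\beta)\cdot\beta=2^{\poly(b,h,w)}.
\]
The bound without $w$ follows from Proposition~\ref{prop:linkage}.

A minor-minimal graph containing two given minors with at most $h$ vertices is minimal with empty boundary. If both are planar, then both are minors of a grid of side $O(h)$~\cite{RST}. The graph does not have this grid as a proper minor, so its treewidth is at most $\poly(h)$~\cite{CC}. \qed

\section{Conclusion}\label{sec:conc}

Up to the polynomials in the exponents, the dependence on the excluded minors is now the same for deletion as for minor testing, both on graphs of bounded treewidth and in general. We do not obtain time $2^{\poly(k,h)}\cdot n^{O(1)}$ for all $\Fc$, which is open even for $k=0$. It would be interesting to reduce deletion to $2^{\poly(k,h)}\cdot n^{O(1)}$ folio computations with $\poly(k,h)$ boundary vertices, so that any progress on minor testing would carry over.

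Theorem~\ref{th:few} uses that the modified graph is a minor of the input, through~\eqref{eq:sandwich} and Lemma~\ref{lem:long}. It says nothing about vertex identification or subgraph complementation. Are these problems also single-exponential in $k+h$ when $\Fc$ contains a planar graph, or does the dependence on $h$ separate them from deletion? For general $\Fc$, our treewidth reduction covers deletions only, and contractions remain to be treated.

Finally, we do not know whether minimal boundaried graphs have size $2^{\poly(b,h)}$ with no assumption on their treewidth. The exponential lower bound on the linkage function, discussed in~\cite{CGKTW}, suggests that nothing better can be expected.

\begin{thebibliography}{99}
\small
\bibitem{ADFST} I. Adler, F. Dorn, F. V. Fomin, I. Sau, and D. M. Thilikos. Faster parameterized algorithms for minor containment. \emph{Theor. Comput. Sci.} 412, 2011.
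\bibitem{BST} J. Baste, I. Sau, and D. M. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. \emph{SIAM J. Comput.} 52, 2023.
\bibitem{CGKTW} D. Cavallaro, M. Gorsky, S. Kreutzer, D. M. Thilikos, and S. Wiederrecht. Optimal bounds for the $k$-disjoint paths problem. arXiv:2605.14902, 2026.
\bibitem{CC} C. Chekuri and J. Chuzhoy. Polynomial bounds for the grid-minor theorem. \emph{J. ACM} 63, 2016.
\bibitem{FLMS} F. V. Fomin, D. Lokshtanov, N. Misra, and S. Saurabh. Planar $\Fc$-deletion: approximation, kernelization and optimal FPT algorithms. \emph{FOCS}, 2012.
\bibitem{GSW} M. Gorsky, M. T. Seweryn, and S. Wiederrecht. The price of homogeneity is polynomial. arXiv:2602.01882, 2026.
\bibitem{KW} K. Kawarabayashi and P. Wollan. A shorter proof of the graph minor algorithm: the unique linkage theorem. \emph{STOC}, 2010.
\bibitem{Kim} E. J. Kim, A. Langer, C. Paul, F. Reidl, P. Rossmanith, I. Sau, and S. Sikdar. Linear kernels and single-exponential algorithms via protrusion decompositions. \emph{ACM Trans. Algorithms} 12, 2016.
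\bibitem{Kor} T. Korhonen. A single-exponential time 2-approximation algorithm for treewidth. \emph{FOCS}, 2021.
\bibitem{Lag} J. Lagergren. Upper bounds on the size of obstructions and intertwines. \emph{J. Combin. Theory Ser. B} 73, 1998.
\bibitem{MOR} D. Marx, B. O'Sullivan, and I. Razgon. Finding small separators in linear time via treewidth reduction. \emph{ACM Trans. Algorithms} 9, 2013.
\bibitem{MSST} L. Morelle, I. Sau, G. Stamoulis, and D. M. Thilikos. Faster parameterized algorithms for modification problems to minor-closed classes. \emph{TheoretiCS} 3, 2024.
\bibitem{MST} L. Morelle, I. Sau, and D. M. Thilikos. Graph modification of bounded size to minor-closed classes as fast as vertex deletion. \emph{ESA}, 2025. Full version: arXiv:2504.16803.
\bibitem{RSV} B. Reed, K. Smith, and A. Vetta. Finding odd cycle transversals. \emph{Oper. Res. Lett.} 32, 2004.
\bibitem{RS5} N. Robertson and P. D. Seymour. Graph minors. V. Excluding a planar graph. \emph{J. Combin. Theory Ser. B} 41, 1986.
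\bibitem{RS13} N. Robertson and P. D. Seymour. Graph minors. XIII. The disjoint paths problem. \emph{J. Combin. Theory Ser. B} 63, 1995.
\bibitem{RS21} N. Robertson and P. D. Seymour. Graph minors. XXI. Graphs with unique linkages. \emph{J. Combin. Theory Ser. B} 99, 2009.
\bibitem{RST} N. Robertson, P. D. Seymour, and R. Thomas. Quickly excluding a planar graph. \emph{J. Combin. Theory Ser. B} 62, 1994.
\bibitem{SST1} I. Sau, G. Stamoulis, and D. M. Thilikos. $k$-apices of minor-closed graph classes. I. Bounding the obstructions. \emph{J. Combin. Theory Ser. B} 161, 2023.
\bibitem{SST2} I. Sau, G. Stamoulis, and D. M. Thilikos. $k$-apices of minor-closed graph classes. II. Parameterized algorithms. \emph{ACM Trans. Algorithms} 18, 2022.
\bibitem{SST3} I. Sau, G. Stamoulis, and D. M. Thilikos. A more accurate view of the Flat Wall Theorem. \emph{J. Graph Theory} 107, 2024.
\end{thebibliography}

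\end{document}
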